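# Driven lattice gases and the tail of the KPZ class conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one dimensional exclusion processes with finite range, configuration dependent jump rates which preserve a Gibbs measure. We assume neither integrability nor attractiveness. For strictly convex flux and step initial data, we find the exact asymptotics of the probability of every configuration lying macroscopically below the limit shape. This gives a large deviation principle for the height function and an explicit rate for its upper tail. For small deviations the rate reduces to the GUE Tracy–Widom tail, with the constant predicted by KPZ scaling theory. The main input holds for every nonzero flux, convex or not. At the Euler scale, also after shocks form, the height function concentrates on weak solutions of the hydrodynamic equation and obeys the Jensen–Varadhan upper bound.

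## 1. Introduction

A driven lattice gas consists of particles on $\mathbb Z$, at most one per site, which make bounded jumps at rates depending on the nearby configuration. We consider those which preserve a finite range Gibbs measure, such as the model of Katz, Lebowitz and Spohn [KLS84]. The KPZ class conjecture [KMH92, Spo12] describes their evolution from step initial data. The height function should follow the Legendre transform of the flux, and fluctuate around it like $\sigma t^{1/3}$ times a GUE Tracy–Widom variable. The constant $\sigma$ should depend only on the curvature of the flux and on the equilibrium density fluctuations.

The conjecture has been verified for exactly solvable systems, among them TASEP [Joh00], ASEP [TW09], the stochastic six vertex model [BCG16] and Hall–Littlewood-PushTASEP [Gho17]. The last paper is our starting point. It checks the predicted constant against exact formulas for one model, and it records the hydrodynamic equation as an expectation of the general theory. The later KPZ fixed point limits for exclusion processes [MQR21, QS23, ACH24] also rest on solvability or on comparison with TASEP; see the discussion in [DaZ24]. A general lattice gas has no exact formulas. It is usually not attractive either, meaning that it has no order preserving coupling.

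We prove the large deviation form of the conjecture for lattice gases with strictly convex flux. Theorem 2.5 shows that below the limit shape, the law at time $t$ is asymptotically a constant multiple of the Gibbs weight. Theorem 2.6 deduces a large deviation principle for the whole height profile, together with the upper tail rate function. In Section 2.4 this rate is seen to reproduce the Tracy–Widom tail with the conjectured $\sigma$.

The upper tail rate was previously found for TASEP in [Sep98, Joh00] and for ASEP in [DZ22]. For TASEP the profile large deviations are part of the work of Quastel and Tsai [QT21], which uses determinantal formulas. They also observe that the optimal path from a wedge is a time reversed Burgers evolution. We carry out that time reversal on the particle system itself, so we must follow a non-attractive process through its shocks.

Hydrodynamics with shocks is classical for attractive systems [Rez91, BGRS06]. Without attractiveness, the relative entropy method [Yau91] needs a smooth solution, and the compensated compactness method of [FT04] needs a symmetric part whose strength diverges. Theorem 2.7 needs neither, and it places no convexity condition on the flux. It also extends to these lattice gases the large deviation upper bound which Jensen [Jen00] and Varadhan [Var04] proved for TASEP.

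The new step in Theorem 2.7 is the exclusion of oscillations between the microscopic and macroscopic scales. The total dissipation is of order one per unit time, so it rarely occurs near a given extremum of the height function. We follow extrema with an exponential transform in the spirit of Gärtner [Gär88]. This shows that the largest function below the height function with slopes in a prescribed interval again solves the hydrodynamic equation. Varying the interval rules out oscillations on all scales at once.

We do not prove the Tracy–Widom limit itself, nor the Jensen–Varadhan lower bound for general paths. Cascades of unbounded length, as in [Gho17], are outside our finite range setting.

### Outline

Section 2 defines the model, states the results and compares them with KPZ scaling theory. Section 3 contains two entropy estimates. Section 4 treats the Euler scale, and Section 5 treats step initial data. Appendix A collects the equilibrium facts.

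## 2. Model and main results

### 2.1. Driven lattice gases on $\mathbb Z$

Fix $R\ge1$. A *bond* is a pair $e=\{x,y\}$ with $x<y\le x+R$, and $x$ is its *base*. For $\eta\in\{0,1\}^{\mathbb Z}$, let $\eta^e$ be obtained by exchanging $\eta(x)$ and $\eta(y)$. Write $\nabla_eF(\eta)=F(\eta^e)-F(\eta)$, and $g_x(\eta)=g(\eta(x+\cdot))$ for a local function $g$. The generator is
$$\mathcal LF=\sum_e c_e\nabla_eF .$$
The rates $c_e\ge0$ are translation covariant, depend only on sites within distance $R$ of $e$, and vanish when $\eta^e=\eta$. Let $U$ be a function of $\eta(0),\dots,\eta(R)$, and let $H=\sum_xU_x$ be the formal Hamiltonian.

**Assumption 2.1.** The following conditions are in force throughout.

1. On every sufficiently large ring, the measure proportional to $e^{-H}$ is stationary.
2. If $e$ is a nearest neighbor bond and $\eta^e\ne\eta$, then $c_e(\eta)+c_e(\eta^e)>0$.

Let $\mu_\rho$ be the Gibbs measure of density $\rho\in[0,1]$, and put $\hat g(\rho)=\mu_\rho(g)$. Let $A(\rho)=\sum_x\operatorname{Cov}_{\mu_\rho}(\eta(0),\eta(x))$. The free energy $s(\rho)$, defined in Appendix A, satisfies $s''=1/A$. The current across $(0,1)$ and the *flux* are
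$$w=\sum_{e=\{x,y\}:\,x\le0<y}c_e\,(\eta(x)-\eta(y)),\qquad j(\rho)=\hat w(\rho).$$
The flux is analytic on $(0,1)$ and vanishes at $0$ and $1$.

The *height function* satisfies $h(x,t)-h(x-1,t)=\eta_t(x)$. It decreases by one at $x$ when a particle crosses $(x,x+1)$ to the right, and increases by one when a particle crosses to the left.

**Example 2.2.** Let a particle jump from $x+1$ to an empty site $x$ at rate $1+\delta(1-\eta(x-1)-\eta(x+2))$, where $|\delta|<1$. This is a Katz–Lebowitz–Spohn model with $U=0$ and
$$j(\rho)=-\rho(1-\rho)\bigl(1+\delta(1-2\rho)\bigr).$$
It is attractive only for $\delta=0$. Its flux is strictly convex for $|\delta|\le1/3$ and has an inflection point otherwise.

### 2.2. Connection with the reversed process

The *reversed process* $\eta^*_t$ has rates $c_e^*(\eta)=c_e(\eta^e)e^{-\nabla_eH(\eta)}$. It also satisfies Assumption 2.1. The next lemma is proved in Appendix A.

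**Lemma 2.3.** *Each $\mu_\rho$ is stationary, and the reversed process has flux $-j$. There is a local function $G$ with*
$$\sum_{e\text{ with base }x}(c_e^*-c_e)=G_x-G_{x+1},\qquad \hat G'=-j/A. \tag{2.1}$$
*The function $q=s'j+\hat G$ is continuous on $[0,1]$, equals $\hat G$ at the endpoints, and satisfies $q'=s'j'$.*

The *step* is the configuration $o(x)=\mathbf 1_{x\ge1}$. Put $h_\eta(x)=\sum_{y\le x}\eta(y)$. Let $\mathcal Y$ be the countable set of $\eta$ with $h_\eta(x)=x_+$ for all large $|x|$, and let $|\eta|$ be the least $n\ge0$ such that this holds for $|x|\ge n$.

Both processes preserve $\mathcal Y$. The leftmost particle and the rightmost hole make bounded jumps at bounded rates, so the growth of $|\eta_t|$ is dominated by a constant times a Poisson process. Define
$$\pi(\eta)=e^{-(H(\eta)-H(o))},\qquad \gamma=q(1)-q(0)=-\int_0^1\frac{j(\rho)}{A(\rho)}\,d\rho .$$

**Lemma 2.4.** *For $\eta\in\mathcal Y$ and $t\ge0$,*
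$$\mathbb P_o(\eta_t=\eta)=e^{-\gamma t}\,\pi(\eta)\,\mathbb P^*_\eta(\eta^*_t=o). \tag{2.2}$$

*Proof.* This is the usual path reversal identity, as in [LS99]. We have $\pi(\eta)c_e(\eta)=\pi(\eta^e)c^*_e(\eta^e)$, and (2.1) gives $\sum_ec_e=\sum_ec_e^*+\gamma$ on $\mathcal Y$. So the density of a path from $o$ to $\eta$ is $e^{-\gamma t}\pi(\eta)$ times the density of its reversal under $\mathbb P^*$. ∎

### 2.3. Main results

Define
$$\phi(y)=\max_{0\le\rho\le1}\{y\rho-j(\rho)\},\qquad \mathcal Y_t=\{\eta\in\mathcal Y:\ h_\eta(x)\le t\phi(x/t)\text{ for all }x\}.$$
For step initial data we assume:

**(S)** The flux is strictly convex, and a particle always has positive rate to jump to an empty left neighbor.

Under (S) we have $v_0:=j'(0)<0<v_1:=j'(1)$, and $\phi(y)=y_+$ outside $(v_0,v_1)$. Concave flux with the opposite step is covered by reflection.

**Theorem 2.5.** *Assume (S). The reversed process has a unique stationary law on $\mathcal Y$. Let $\kappa>0$ be its mass at $o$. For every $\varepsilon\in(0,1)$,*
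$$\mathbb P_o(\eta_t=\eta)=(\kappa+o(1))\,e^{-\gamma t}\,\pi(\eta)\qquad\text{as }t\to\infty,$$
*uniformly over $\eta\in\mathcal Y_{(1-\varepsilon)t}$.*

In particular, when $U=0$, all these configurations are asymptotically equally likely. For finite range exclusion without speed change, such stationary laws are the blocking measures of Bramson and Mountford [BM02].

We interpolate height functions linearly in space. Let $\mathcal G$ be the space of nondecreasing $1$-Lipschitz functions on $\mathbb R$, with the locally uniform topology.

**Theorem 2.6.** *Assume (S) and start from the step, with $h(x,0)=x_+$.*

*(a) The profiles $y\mapsto h(yt,t)/t$ satisfy the large deviation principle in $\mathcal G$ with speed $t$ and rate function*
$$I(g)=\int_{v_0}^{v_1}\bigl[s(g'(y))-s(\phi'(y))\bigr]dy\quad\text{if }y_+\le g(y)\le\phi(y)\text{ for all }y,$$
*and $I(g)=\infty$ otherwise.*

*(b) For $y\in(v_0,v_1)$ and $0<z<\phi(y)-y_+$,*
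$$\lim_{t\to\infty}-\frac1t\log\mathbb P_o\bigl(t\phi(y)-h(yt,t)\ge zt\bigr)=\Phi_y(z):=\int_0^1\frac{\bigl(y\rho-j(\rho)-\phi(y)+z\bigr)_+}{A(\rho)}\,d\rho .$$

We now drop (S) and allow any initial configuration, with $h(0,0)=0$. Fix $T$ and put $h^N(u,t)=h(Nu,Nt)/N$. We view $h^N$ in the space of locally bounded functions on $\mathbb R\times[0,T]$, with a metric $d$ for locally uniform convergence.

If $h$ is Lipschitz, $\rho=h_u\in[0,1]$, and $h_t+j(h_u)=0$ almost everywhere, set
$$\mathcal I(h)=\sup_{\psi}\;-\iint\bigl[\psi_t\,s(\rho)+\psi_u\,q(\rho)\bigr]du\,dt .$$
The supremum is over $\psi\in C_c^\infty(\mathbb R\times(0,T))$ with $0\le\psi\le1$. For all other $h$, set $\mathcal I(h)=\infty$. This is the Jensen–Varadhan functional.

**Theorem 2.7.** *Suppose only that $j\not\equiv0$. For every closed set $F$,*
$$\limsup_{N\to\infty}\frac1N\log\sup_\eta\mathbb P_\eta(h^N\in F)\le-\inf_F\mathcal I .$$
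*Moreover, every limit in law of $h^N$ satisfies, in the sense of distributions,*
$$\partial_t\rho+\partial_uj(\rho)=0,\qquad \partial_ts(\rho)+\partial_uq(\rho)\le0 .$$

For nonconvex flux, one entropy inequality does not select a unique weak solution [LeF02], and we claim no uniqueness. For convex flux it does [Pan94, DOW04]. We need this consequence for the reversed process.

**Corollary 2.8.** *If $j$ is strictly convex and $h^N(\cdot,0)\to g$, then $h^N$ converges in probability to $\min_v\{g(v)+t\phi((u-v)/t)\}$.*

### 2.4. KPZ scaling theory

Assume (S). Fix $y\in(v_0,v_1)$, let $\rho_0=\phi'(y)$, and suppose $j''(\rho_0)>0$. The KPZ class conjecture asserts that
$$\frac{t\phi(y)-h(yt,t)}{\sigma t^{1/3}}\Rightarrow F_{GUE},\qquad \sigma=\Bigl(\tfrac12j''(\rho_0)A(\rho_0)^2\Bigr)^{1/3}.$$
We have $1-F_{GUE}(r)=\exp(-(\frac43+o(1))r^{3/2})$ as $r\to\infty$. The conjecture therefore suggests the rate $\frac43(z/\sigma)^{3/2}$ for a small deviation $zt$.

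The numerator in $\Phi_y$ is the positive part of $z-\frac12j''(\rho_0)(\rho-\rho_0)^2+O(|\rho-\rho_0|^3)$. Hence, as $z\downarrow0$,
$$\Phi_y(z)\sim\frac{4z}{3A(\rho_0)}\sqrt{\frac{2z}{j''(\rho_0)}}=\frac43\Bigl(\frac z\sigma\Bigr)^{3/2}.$$
Both the exponent and the constant agree with the conjecture. For ASEP with unit drift, $\Phi_0(z/4)=\sqrt z-(1-z)\tanh^{-1}\sqrt z$, which is the rate in [DZ22].

Identity (2.2) also detects the scale $t^{1/3}$. Integration by parts and the substitution $y=j'(\rho)$ give
$$\int_{\mathbb R}\bigl[s(\phi'(y))-s(\mathbf 1_{y>0})\bigr]dy=-\int_0^1j's'\,d\rho=-\gamma. \tag{2.3}$$

**Proposition 2.9.** *Assume (S) and $U=0$. For some $c>0$, with probability tending to one, $\max_x|h(x,t)-t\phi(x/t)|\ge c\,(t/\log t)^{1/3}$.*

*Proof.* Take $M$ large, so that $|\eta_t|\le Mt$ with probability tending to one. Let $E$ be the set of $\eta$ with $|\eta|\le Mt$ whose height is everywhere within $D\ge1$ of $t\phi(\cdot/t)$.

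Let $\nu$ be the product measure on $(-Mt,Mt]$ whose density $\rho_x$ is $\phi'(x/t)$ truncated to $[1/t,1-1/t]$. Then
$$\log\nu(\eta)=\sum_xs(\rho_x)+\sum_xs'(\rho_x)(\eta(x)-\rho_x).$$
The first sum is $-\gamma t+O(\log t)$ by (2.3). On $E$ the second is $O(D\log t)$, by summation by parts, since $s'(\rho_x)$ is monotone and bounded by $\log t$. So (2.2) gives $\mathbb P_o(\eta_t\in E)\le e^{CD\log t}\nu(E)$.

Cut the region where $\rho_x\in[\frac14,\frac34]$ into blocks of length $C'D^2$. For large $C'$, each block sum lies within $2D$ of a prescribed value with probability at most $\frac12$. Thus $\nu(E)\le2e^{-c't/D^2}$. Take $D=c(t/\log t)^{1/3}$ with $c$ small. ∎

## 3. Entropy balance and local equilibrium

This section localizes the entropy arguments of [Hol71, GPV88]; compare also [Jen00, Kos01].

Let $\mathbb Q$ be a law on trajectories with finite relative entropy $\mathrm{KL}(\mathbb Q|\mathbb P_\eta)$, and write $\mathbb E$ for its expectation. Under $\mathbb Q$ the exchange at $e$ has a predictable intensity $\tilde c_e(t)$. Girsanov's theorem [Léo12] gives
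$$\sum_e\int\mathcal C_e(t)\,dt\le\mathrm{KL}(\mathbb Q|\mathbb P_\eta),\qquad \mathcal C_e:=\mathbb E\bigl[\tilde c_e\log(\tilde c_e/c_e)-\tilde c_e+c_e\bigr]. \tag{3.1}$$
We use Young's inequality
$$\tilde cX\le\bigl(\tilde c\log(\tilde c/c)-\tilde c+c\bigr)+c(e^X-1). \tag{3.2}$$
Taking $X=\pm\beta$ with $0<\beta\le1$ shows that, for a bounded random variable $F\ge0$,
$$\mathbb E\bigl[|\tilde c_e-c_e|F\bigr]\le C\beta\,\mathbb EF+\beta^{-1}\|F\|\,\mathcal C_e. \tag{3.3}$$
Here and below $\|F\|$ is the essential supremum under $\mathbb Q$.

Let $\Lambda$ be a finite interval. Let $H_\Lambda$ be the sum of the $U_x$ with $[x,x+R]\subset\Lambda$, and let $p^\Lambda_t$ be the law of $\eta_t$ on $\Lambda$. For $0<\theta\le1$ set
$$f=p_t^\Lambda e^{H_\Lambda},\qquad S_\Lambda(t)=\mathbb E\log f,\qquad \Psi_e^\theta=\frac1\theta\,\mathbb E\Bigl[c_e\Bigl(\Bigl(\frac{f(\eta^e)}{f(\eta)}\Bigr)^\theta-1\Bigr)\Bigr].$$
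Summing over configurations on $\Lambda$ shows that $\mathbb E[f(\eta^e)/f(\eta)]\le C$. Hence $-C/\theta\le\Psi_e^\theta\le C$.

A bond with base $x$ is *interior* if $[x-2R,x+2R]\subset\Lambda$. For such a bond define the dissipation
$$\mathcal D_e=\sum_{\xi\in\{0,1\}^\Lambda}e^{-H_\Lambda(\xi)}c_e(\xi)\bigl(\nabla_e\sqrt f(\xi)\bigr)^2 .$$

**Lemma 3.1.** *For any choice of $\theta_e\in(0,1]$, in the sense of distributions,*
$$\frac{d}{dt}S_\Lambda\le\sum_{e\cap\Lambda\ne\emptyset}\bigl(\mathcal C_e/\theta_e+\Psi_e^{\theta_e}\bigr).$$
*For interior bonds, $\Psi_e^1\le\mathbb E[c_e^*-c_e]$ and $\Psi_e^{1/2}=\mathbb E[c_e^*-c_e]-\mathcal D_e$.*

*Proof.* Put $f_\varepsilon=(p_t^\Lambda+\varepsilon)e^{H_\Lambda}$. The function $\sum_\xi(p_t^\Lambda+\varepsilon)\log(p_t^\Lambda+\varepsilon)+\mathbb EH_\Lambda$ is absolutely continuous, with derivative $\sum_e\mathbb E[\tilde c_e\nabla_e\log f_\varepsilon]$. Apply (3.2) with $X=\theta_e\nabla_e\log f_\varepsilon$, and let $\varepsilon\to0$ by bounded convergence.

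The last two claims follow from $\sum_\xi e^{-H_\Lambda(\xi)}c_e(\xi)f(\xi^e)=\mathbb Ec_e^*$. ∎

For $B\subset\Lambda$, let $\Pi_B$ be conditional expectation under the weight $e^{-H_\Lambda}$, given the configuration outside $B$ and the number of particles in $B$. Write $\rho_k(x)=k^{-1}\sum_{i=1}^k\eta(x+i)$, and let $\operatorname{Ent}$ denote Shannon entropy.

**Lemma 3.2.** *Let $\Lambda'\subset\Lambda$ be an interval all of whose bonds are interior, and put $\mathcal D(\Lambda')=\sum_{e\subset\Lambda'}\mathcal D_e$.*

*(a) If $B\subset\Lambda'$ and $F\ge0$ is a function on $\{0,1\}^\Lambda$, then*
$$\mathbb EF\le2\,\mathbb E\,\Pi_BF+C(|\Lambda'|)\,\|F\|\,\mathcal D(\Lambda').$$

*(b) If $B=\Lambda'=(x,x+k]$, then for every $W\subset\Lambda\setminus B$,*
$$\bigl|\mathbb EH_B-\operatorname{Ent}(\eta_B\mid\eta_W)-k\,\mathbb Es(\rho_k(x))\bigr|\le o(k)+C(k)\,\mathcal D(B).$$

*Proof.* By Assumption 2.1(2), the exchanges inside $\Lambda'$ connect all configurations on $\Lambda'$ with a given particle number. The Poincaré inequality on these finite graphs gives, in $L^2(e^{-H_\Lambda})$,
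$$\|\sqrt f-\Pi_B\sqrt f\|_2^2\le\|\sqrt f-\Pi_{\Lambda'}\sqrt f\|_2^2\le C(|\Lambda'|)\,\mathcal D(\Lambda').$$
For (a), first set $F$ to zero where $f=0$. Then use $f\le2\Pi_Bf+2(\sqrt f-\Pi_B\sqrt f)^2$ and the symmetry of $\Pi_B$.

For (b), the logarithmic Sobolev inequality on a finite set gives $\mathbb E\log(f/\Pi_Bf)\le C(k)\mathcal D(B)$. With (A.1), this says that
$$\operatorname{Ent}\bigl(\eta_B\mid\eta_{\Lambda\setminus B},\rho_k(x)\bigr)\ge\mathbb EH_B-k\,\mathbb Es(\rho_k(x))-o(k)-C(k)\mathcal D(B).$$
The left side is at most $\operatorname{Ent}(\eta_B\mid\eta_W)$. Conversely, $\operatorname{Ent}(\eta_B\mid\eta_W)\le\log(k+1)+\operatorname{Ent}(\eta_B\mid\rho_k(x))$. By the Gibbs variational principle and (A.1), this is at most $\mathbb EH_B-k\,\mathbb Es(\rho_k(x))+o(k)$. ∎

## 4. Euler scaling limit

This section proves Theorem 2.7 and Corollary 2.8. Assume $j\not\equiv0$.

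Let $\mathcal K$ be the compact set of Lipschitz functions with $h(0,0)=0$, $0\le h_u\le1$ and $|h_t|\le C_*$. A space-time square of side $\delta N$ contains at most $C\delta^2N^2$ exchanges, except with probability $e^{-c\delta^2N^2}$. On that event the height varies by at most $C'\delta N$ in the square. So, for $C_*$ large, $h^N$ lies in any given neighborhood of $\mathcal K$ up to a superexponentially small probability.

By a finite covering argument, both assertions of Theorem 2.7 follow from the local bound
$$\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\sup_\eta\mathbb P_\eta\bigl(d(h^N,h)\le\delta\bigr)\le-\mathcal I(h),\qquad h\in\mathcal K. \tag{4.1}$$

Suppose the left side equals $-i_0>-\infty$. Along a subsequence, choose $\delta_N\to0$ and initial configurations for which the event $\{d(h^N,h)\le\delta_N\}$ has probability at least $e^{-N(i_0+o(1))}$. Let $\mathbb Q_N$ be the law conditioned on this event. Its relative entropy is at most $N(i_0+o(1))$.

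Fix $M$, put $\mathcal O=(-M,M)\times(0,T)$, and compute $\mathcal D_e$ in $\Lambda=[-MN,MN]$. Apply Lemma 3.1 with all $\theta_e=\frac12$. The terms $c_e^*-c_e$ telescope by (2.1), and $|S_\Lambda|\le CN$. Therefore
$$\int_0^{NT}\sum_{e\text{ interior}}\mathcal D_e(t)\,dt\le CN. \tag{4.2}$$
Let $x_e$ be the base of $e$. Along a further subsequence, the measures $\sum_e\mathcal C_e(Nt)\delta_{x_e/N}(du)\,dt$ and $\sum_e\mathcal D_e(Nt)\delta_{x_e/N}(du)\,dt$ converge on $\mathcal O$ to finite measures $\mathfrak c$ and $\mathfrak d$. By (3.1), $\mathfrak c$ has mass at most $i_0$. Write $\rho=h_u$.

**Proposition 4.1.** *We have $h_t+j(\rho)=0$ almost everywhere in $\mathcal O$. Along a subsequence in $N$,*
$$\lim_{k\to\infty}\lim_{N\to\infty}\iint_{\mathcal O}\mathbb E\bigl|\rho_k(\lfloor Nu\rfloor)(\eta_{Nt})-\rho(u,t)\bigr|\,du\,dt=0. \tag{4.3}$$

**Proposition 4.2.** *In $\mathcal O$ we have $\partial_ts(\rho)+\partial_uq(\rho)\le\mathfrak c$.*

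Since $M$ is arbitrary, the two propositions give $\mathcal I(h)\le i_0$. This is (4.1), so Theorem 2.7 follows from them.

### 4.1. A Gärtner transform: proof of Proposition 4.1

Pass to a subsequence along which, for every $k$, the law of $\rho_k(\lfloor Nu\rfloor)$ at time $Nt$ converges weak-$*$, as a function of $(u,t)$, to a law $\nu^k_{u,t}$. Almost every point $z=(u_0,t_0)$ has the following properties:

- $h$ is differentiable at $z$, with $p:=h_u(z)$ and $\bar\jmath:=-h_t(z)$;
- $z$ is a Lebesgue point of every $\nu^k$, and each $\nu_z^k$ has mean $p$;
- the ball of radius $r$ around $z$ has $(\mathfrak c+\mathfrak d)$-mass $O(r^2)$.

Fix such a point, and let $\nu$ be a limit point of $\nu_z^k$ as $k\to\infty$. By bounded convergence, it suffices to prove $\bar\jmath=j(p)$ and $\nu=\delta_p$.

**Lemma 4.3.** *For $-1<a<p<b<2$ there are random variables $X,Y\in[0,1]$ such that $X$ has law $\nu$ and*
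$$a\le Y\le b,\qquad Y\in\{a,b,X\},\qquad EY=p,\qquad Ej(Y)=\bar\jmath .$$

We first deduce the proposition. Take $a=p-\delta$ and $b=p+2\delta$. Letting $\delta\to0$ gives $\bar\jmath=j(p)$. If $p\in\{0,1\}$, then $\nu=\delta_p$ because its mean is $p$.

Now let $0<p<1$. The flux is analytic and not affine, so
$$j(p+v)-j(p)-j'(p)v=j_mv^m+O(|v|^{m+1})$$
for some $m\ge2$ and $j_m\ne0$. Let $Z$ be a limit in law of $(Y-p)/\delta$. Then $EZ=EZ^m=0$.

Since $\nu((a,b)\setminus\{p\})\to0$, the variable $Z$ takes values in $\{-1,0,2\}$, and $P(Z=0)\le\nu(\{p\})$. The two moment conditions give $P(Z=-1)=2P(Z=2)$ and $(2^m+2(-1)^m)P(Z=2)=0$. Hence $Z=0$ almost surely, and $\nu=\delta_p$. ∎

*Proof of Lemma 4.3.* Let $n=\lfloor rN\rfloor$. Shift the lattice so that $\lfloor Nu_0\rfloor$ is the origin, and consider times in $\mathcal T=[Nt_0-n,Nt_0+n]$. Put
$$\beta=k^{-2},\qquad K=k^4,\qquad V(i)=\max(ai,bi).$$
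In this proof $h(y)$ is the microscopic height. For $|x|\le n$ and $|y|\le2n$ define
$$Z_x=\sum_{|y|\le2n}e^{-\beta(h(y)+V(x-y))},\qquad m_{xy}=\frac{e^{-\beta(h(y)+V(x-y))}}{Z_x},\qquad \tilde h(x)=-\frac1\beta\log Z_x .$$
Thus $\tilde h$ is a softened version of the largest function below $h$ with slopes in $[a,b]$. The weights $m_{xy}$ depend only on $\eta$. They define a probability average
$$\langle F\rangle=\frac1{2n(2n+1)}\int_{\mathcal T}\mathbb E\sum_{x,y}m_{xy}F(x,y,\eta_t)\,dt .$$
Below, $o(1)$ refers to $N\to\infty$, then $r\to0$, then $k\to\infty$.

*Step 1: the weights.* For large $N$, the height in our box is $\mathbb Q_N$-almost surely within $\varepsilon_rn$ of a fixed affine function with gradient $(p,-\bar\jmath)$. Here $0<\varepsilon_r\to0$ as $r\to0$. With $c=\min(b-p,p-a)$, this gives
$$h(y)+V(x-y)-h(x)\ge c|x-y|-2\varepsilon_rn .$$
So $m_{xy}$ is exponentially small in $N$ when $|x-y|\ge4\varepsilon_rn/c$. In particular, the cutoff at $|y|=2n$ may be ignored when we shift $y$ by bounded amounts. Also, almost surely,
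$$\bar m_y:=\sum_xm_{xy}\le C\varepsilon_rn,\qquad|\tilde h(x)-h(x)|\le C\varepsilon_rn. \tag{4.4}$$
The time integral of $\sum_e(\mathcal C_e+\mathcal D_e)$ over the bonds near the box is $O(r^2N)=O(rn)$.

Two further bounds hold for every configuration. First, $m_{x,y+1}/m_{xy}\in[e^{-3\beta},e^{3\beta}]$, which implies $m_{xy}\le C\beta$. Second, changing $\eta$ at $2k$ sites changes $m_{xy}$ by a factor of at most $e^{4\beta k}\le2$, however far apart those sites are.

*Step 2: local equilibrium under the weights.* We claim that
$$\Bigl\langle\Bigl|\frac1k\sum_{i=1}^kw_{y+i}-j(\rho_k(y))\Bigr|\Bigr\rangle=o(1),\qquad\max_{k\le|i|\le K}\bigl\langle|\rho_k(y+i)-\rho_k(y)|\bigr\rangle=o(1). \tag{4.5}$$
Let $F_y$ be either absolute value, and let $B$ be the block or the pair of blocks in it. By Step 1, (A.2) and (A.3), we have $\Pi_B(\bar m_yF_y)\le o(1)\,\bar m_y$.

Apply Lemma 3.2(a) to $\bar m_yF_y$, sum over $y$, and integrate in time. Since $\sum_y\bar m_y=2n+1$, the first term contributes $o(1)$. By (4.4), the dissipation contributes at most $C(k)\,n^{-2}\cdot\varepsilon_rn\cdot rn=o(1)$. This proves (4.5).

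Repeat the argument with $m_{y+i,y}$ in place of $\bar m_y$, and sum over $k\le|i|\le K$. The pairs with $|x-y|<k$ have total weight $O(\beta k)$. We obtain
$$\bigl\langle|\rho_k(x)-\rho_k(y)|\,\mathbf 1_{|x-y|\le K}\bigr\rangle=o(1). \tag{4.6}$$

*Step 3: the density at $y$.* Since $\sum_ym_{x,y\pm K}\le1$, both inequalities $m_{x,y\pm K}\le e^km_{xy}$ hold outside a set of weight $2e^{-k}$. With $i=x-y$ they read
$$\frac{h(y+K)-h(y)}K\ge\frac{V(i)-V(i-K)}K-\frac1k,\qquad\frac{h(y)-h(y-K)}K\le\frac{V(i+K)-V(i)}K+\frac1k .$$
By (4.5), both left sides equal $\rho_k(y)+o(1)$ in mean.

Both difference quotients of $V$ lie in $[a,b]$. They equal $b$ if $i\ge K$, and they equal $a$ if $i\le-K$. When $|i|<K$ we use (4.6). Hence every limit law $(X,Y)$ of $(\rho_k(x),\rho_k(y))$ satisfies $a\le Y\le b$ and $Y\in\{a,b,X\}$.

Because $\sum_ym_{xy}=1$, the law of $\rho_k(x)$ tends to $\nu_z^k$ as $N\to\infty$ and $r\to0$. So we may choose the limit with $X\sim\nu$.

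*Step 4: the two moments.* Shifting $y$ in $Z_{x+1}$ gives
$$\tilde h(x+1)-\tilde h(x)=\sum_ym_{xy}\,\eta(y+1)+O(\beta).$$
Sum over $x$ and use (4.4). This gives $\langle\eta(y+1)\rangle=p+o(1)$.

An exchange at $e$ changes $h$ at no more than $R$ sites, by increments $\nabla_eh(y)$ of one sign. It therefore changes $\sum_x\tilde h(x)$ by $(1+O(\beta))\sum_y\bar m_y\nabla_eh(y)$. Moreover, $\sum_ec_e\nabla_eh(y)=-w_y$.

Now compute the mean change of $\sum_x\tilde h(x)$ during $\mathcal T$ from its compensator, and divide by $2n(2n+1)$. By (4.4), the result is $-\bar\jmath+o(1)$. By (3.3), replacing $\tilde c_e$ with $c_e$ changes it by $O(\beta+\beta^{-1}\varepsilon_rr)$. Hence $\langle w_y\rangle=\bar\jmath+o(1)$.

Finally, $m_{x,y+i}=(1+O(\beta k))m_{xy}$ for $|i|\le k$. So $\eta(y+1)$ and $w_y$ may be replaced by their block averages. With (4.5), we get $EY=p$ and $Ej(Y)=\bar\jmath$. ∎

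### 4.2. The second law: proof of Proposition 4.2

We regard functions of a site $x$ and a microscopic time as functions of $(u,t)$, evaluated at $(\lfloor Nu\rfloor,Nt)$. Limits are taken locally in $\mathcal O$, first in $N$ and then in $k$.

By (3.1) and (4.2), the sum of $\mathcal C_e+\mathcal D_e$ over the bonds within a fixed distance of $x$ tends to zero in $L^1$. So Lemma 3.2(a), (A.2) and (4.3) give
$$\mathbb Eg_x\to\hat g(\rho)\quad\text{weak-}*\text{ for every local }g. \tag{4.7}$$

Fix a small $\delta>0$. We apply Lemma 3.1 to $\Lambda_x=(x,y]$, where $y=x+\lfloor\delta N\rfloor$. Take $\theta_e=1$ on its interior bonds, and $\theta_e=\theta<1$ on the other bonds that meet it. The interior terms are bounded using (2.1) and (4.7). It remains to identify the limits of $S_{\Lambda_x}$ and of the boundary terms.

*Step 1: the entropy.* Cut $\Lambda_x$ into blocks of length $k$ and use the chain rule for entropy. Lemma 3.2(b) and (4.3) give
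$$N^{-1}S_{\Lambda_x}\to\int_u^{u+\delta}s(\rho(v,t))\,dv\quad\text{in }L^1_{loc}.$$

*Step 2: the right boundary term.* Put $\Delta=(y-4R,y+2R]$. Let $\omega$ be the conditional law of $\eta_\Delta$ given $\eta_{\Lambda_x\setminus\Delta}$, and let $\omega^-$ be its marginal on $\Delta\cap\Lambda_x$. The sum of $\Psi_e^\theta$ over the non-interior bonds at the right end is $\mathbb E\,\Gamma_\theta(\omega)$, where
$$\Gamma_\theta(\omega)=\frac1\theta\sum_e\sum_\xi\omega(\xi)c_e(\xi)\Bigl[\Bigl(\frac{\omega^-(\xi^e)}{\omega^-(\xi)}e^{\nabla_eH_{\Lambda_x}(\xi)}\Bigr)^\theta-1\Bigr].$$
This is a fixed function on a finite dimensional simplex. It is continuous, because $\omega(\xi)\,\omega^-(\xi)^{-\theta}\le\omega(\xi)^{1-\theta}$.

Let $\omega^\rho$ be the same conditional law under $\mu_\rho$. It depends only on the $R$ sites before $\Delta$, and it extends continuously to $\rho\in[0,1]$. We claim that
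$$\mathbb E\,\|\omega-\omega^{\rho(u+\delta,t)}\|_{TV}\to0\quad\text{in }L^1_{loc}. \tag{4.8}$$

To see this, take a block $B=(x',x'+k]$. Let $W$ be the sites of $[-MN,MN]$ to its left, and put $\bar\rho=\mathbb E\rho_k(x')$. By (A.4), the conditional relative entropy of $\eta_B$ given $\eta_W$, with respect to $\mu_{\bar\rho}$, is
$$\mathbb EH_B-\operatorname{Ent}(\eta_B\mid\eta_W)-ks(\bar\rho)+O(1).$$
If $\bar\rho\in\{0,1\}$, the two laws are the same point mass. By Lemma 3.2(b) and (4.3), this relative entropy is $o(k)$ in $L^1_{loc}$.

The chain rule writes it as a sum of nonnegative terms, one for each site of $B$. If $\Delta\subset B$, the mean relative entropy of $\omega$ with respect to $\omega^{\bar\rho}$ is at most the sum of the terms in $\Delta$. Indeed, dropping distant sites from the conditioning can only decrease it, by convexity. Averaging over the position of $B$ and applying Pinsker's inequality proves (4.8).

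Now $\Gamma_\theta(\omega^\rho)$ is a finite combination of local functions, with coefficients continuous in $\rho$. By (4.7) and (4.8), the right boundary term converges weakly to $\bar\Gamma_\theta(\rho(u+\delta,t))$, where $\bar\Gamma_\theta(\rho)=\mu_\rho[\Gamma_\theta(\omega^\rho)]$.

*Step 3: its value.* The number $\bar\Gamma_\theta(\rho)$ is the boundary term for the law $\mu_\rho$ itself. It vanishes for $\rho\in\{0,1\}$. For $0<\rho<1$, (A.5) gives
$$\log f=s'(\rho)\sum_{i\in\Lambda_x}\eta(i)+F_-+F_+,$$
where $F_-$ and $F_+$ depend on the first and last $R$ sites. Every bond that changes $F_+$ is a right boundary bond. So, as $\theta\downarrow0$,
$$\bar\Gamma_\theta(\rho)\downarrow\sum_e\mu_\rho(c_e\nabla_e\log f)=-s'(\rho)j(\rho)+\mu_\rho(\mathcal LF_+)=-s'(\rho)j(\rho).$$
The same argument at the left end gives $+s'(\rho)j(\rho)$.

Let $N\to\infty$ in Lemma 3.1, and then let $\theta\downarrow0$ by monotone convergence. The boundary costs $\mathcal C_e/\theta$ disappear in the first limit. Since $q=s'j+\hat G$, we obtain, as distributions,
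$$\partial_t\int_u^{u+\delta}s(\rho)\,dv\le\int_u^{u+\delta}\mathfrak c+q(\rho(u,t))-q(\rho(u+\delta,t)).$$
Divide by $\delta$ and let $\delta\to0$. ∎

### 4.3. Proof of Corollary 2.8

We follow the level set argument of [DOW04]. We include it because $s'$ is unbounded.

Let $h$ be a limit as in Theorem 2.7. By Jensen's inequality its mollifications satisfy $h_t+j(h_u)\le0$, so $h$ is a viscosity subsolution.

Suppose $\zeta$ is smooth and $h-\zeta$ has a strict local minimum, equal to $0$, at $z$. Near $z$ put $\psi=(\delta+\zeta-h)_+$. For small $\delta$ this is a compactly supported Lipschitz function. Let $X$ be a limit in law, as $\delta\to0$, of $\rho$ at a uniform point of $\{\psi>0\}$.

The identity $\iint\nabla\psi=0$ gives $EX=\zeta_u(z)$ and $Ej(X)=-\zeta_t(z)$. The entropy inequality, tested with $\psi$, then gives
$$\operatorname{Cov}(s(X),j(X))\ge\operatorname{Cov}(q(X),X).$$
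On the other hand, for $a<b$,
$$(b-a)(q(b)-q(a))-(j(b)-j(a))(s(b)-s(a))=\frac12\iint_{[a,b]^2}(s'(u)-s'(v))(j'(u)-j'(v))\,du\,dv>0 .$$
Applied to two independent copies of $X$, this shows that $X$ is constant. Hence $\zeta_t+j(\zeta_u)=0$ at $z$, and $h$ is a viscosity solution. The Lipschitz viscosity solution is unique and is given by the Hopf–Lax formula [Ish84, BE84]. ∎

## 5. Asymptotics from the step initial condition

Assume (S). In view of (2.2), we need to know when the reversed process reaches the step. The answer comes from the following proposition. We first derive the theorems from it.

**Proposition 5.1.** *As $t\to\infty$, $\ \sup_{\eta\in\mathcal Y_t}\mathbb E^*_\eta|\eta_t^*|=o(t)$.*

### 5.1. Proof of Theorem 2.5

Let $C_0=2/\phi(0)$. If $|\eta|=n\ge1$, then $\eta\in\mathcal Y_{C_0n}$. Indeed, $h_\eta\le n$ on $[-n,n]$, while $t\phi(x/t)\ge t\phi(0)-n$ there.

By Proposition 5.1 there is therefore an $n_0$ with
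$$\mathbb E_\eta^*\bigl|\eta^*_{C_0|\eta|}\bigr|\le|\eta|/2\qquad\text{whenever }|\eta|>n_0 .$$
Iterating, we find that the mean time to reach the finite set $\{|\eta|\le n_0\}$ is at most $2C_0|\eta|$.

By (S), reversed particles can always jump to an empty right neighbor. So from this finite set, $o$ is reached within unit time with probability bounded below. The mean of $|\eta^*|$ after that unit of time is bounded. Repeating the attempts, the hitting time $T_o$ of the step satisfies
$$\mathbb E^*_\eta T_o\le C(1+|\eta|). \tag{5.1}$$

Thus $o$ is reached from every state, and it is either absorbing or positive recurrent. There is a unique stationary law, and $\mathbb P_o^*(\eta_t^*=o)\to\kappa>0$.

For $\eta\in\mathcal Y_{(1-\varepsilon)t}$, Proposition 5.1 and (5.1) give $T_o\le(1-\varepsilon/2)t$ with probability tending to one, uniformly in $\eta$. By the strong Markov property, $\mathbb P^*_\eta(\eta_t^*=o)\to\kappa$ uniformly. Now apply (2.2). ∎

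### 5.2. Proof of Theorem 2.6

(a) Suppose that $g\in\mathcal G$ equals $y_+$ outside a bounded interval $J$ containing $0$ in its interior. Consider the $\eta\in\mathcal Y$ which agree with the step outside $tJ$ and whose rescaled height is within $\delta$ of $g$. As $t\to\infty$ and then $\delta\to0$, their total $\pi$-weight is
$$\exp\Bigl(-t\int_J\bigl[s(g')-s(\mathbf 1_{y>0})\bigr]dy+o(t)\Bigr). \tag{5.2}$$
To see this, partition $J$ into short intervals, fix the heights at their endpoints, apply (A.1) to each, and refine the partition. If $y_+\le g\le\phi$, then (2.3) shows that $e^{-\gamma t}$ times (5.2) is $e^{-tI(g)+o(t)}$.

*Upper bound.* Suppose $\mathcal I(h)<\infty$ and $h(u,0)=u_+$. The mollifications of $h$ satisfy $h_t+yh_u\le yh_u-j(h_u)\le\phi(y)$. Integrating along the line $u=yt$ gives $h(y,1)\le\phi(y)$.

By Theorem 2.7, the profile is therefore superexponentially close to the compact set $\{y_+\le g\le\phi\}$. Also, $\mathbb P_o(|\eta_t|>Mt)\le e^{-c(M)t}$ with $c(M)\to\infty$. Near each point of the compact set, combine the bound $\mathbb P_o(\eta_t=\eta)\le e^{-\gamma t}\pi(\eta)$ with (5.2) for $J=[-M,M]$. A finite covering gives the upper bound.

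*Lower bound.* Let $y_+\le g\le\phi$. Put $g_\varepsilon(y)=(1-\varepsilon)g(y/(1-\varepsilon))$, define $\phi_\varepsilon$ in the same way, and take $J=(1-\varepsilon)[v_0,v_1]$.

We have $\partial_t[t\phi(y/t)]=-j(\phi'(y/t))>0$ when $v_0<y/t<v_1$. Hence $g_\varepsilon\le\phi_\varepsilon<\phi_{\varepsilon/2}$ on $J$. For small $\delta$, the configurations counted in (5.2) for $g_\varepsilon$ therefore belong to $\mathcal Y_{(1-\varepsilon/2)t}$. By Theorem 2.5 their total probability is $e^{-tI(g_\varepsilon)+o(t)}$. Finally, $g_\varepsilon\to g$ and $I(g_\varepsilon)=(1-\varepsilon)I(g)+\varepsilon\gamma\to I(g)$.

(b) Put $a=\phi(y)-z$. Let $\rho_-<\rho_+$ be the two solutions in $(0,1)$ of $y\rho-j(\rho)=a$, and define
$$g_*(x)=\max_{\rho\in[0,1]\setminus(\rho_-,\rho_+)}\{x\rho-j(\rho)\}.$$
This convex function equals $\phi$ except on two tangent segments, which meet at $(y,a)$.

If $x_+\le g\le\ph i$ and $g(y)\le a$, convexity of $s$ gives
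$$I(g)-I(g_*)\ge\int_{v_0}^{v_1}s'(g_*')\,(g-g_*)'\,dx=\int_{(v_0,v_1)}(g_*-g)\,d\bigl[s'(g_*')\bigr]\ge0 .$$
The last measure is positive and is carried by $\{g_*=\phi\}\cup\{y\}$, where $g\le g_*$. The boundary term at $v_0$ vanishes because $|g-g_*|\le(x-v_0)\phi'(x)$ there and $\rho s'(\rho)\to0$ as $\rho\to0$. The term at $v_1$ vanishes in the same way.

Integrating by parts as in (2.3), we find
$$I(g_*)=\int_{\rho_-}^{\rho_+}s'(\rho)(j'(\rho)-y)\,d\rho=\int_{\rho_-}^{\rho_+}s''(\rho)\bigl(y\rho-j(\rho)-a\bigr)d\rho=\Phi_y(z).$$
Since $\Phi_y$ is continuous, the upper and lower bounds from (a) agree. ∎

### 5.3. Proof of Proposition 5.1

Hydrodynamics controls all but $o(t)$ particles. The next lemma prevents the remaining ones from lagging behind. Let $X_t$ be the position of the leftmost particle of the reversed process.

**Lemma 5.2.** *There is a constant $C_1$ with the following property. Let $\tau\to\infty$, and take initial configurations with $X_0=0$ and $o(\tau)$ particles in $[0,C_1\tau]$. Then $X_\tau/\tau\to-v_0$ in probability.*

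*Proof.* Delete all particles beyond $C_1\tau$. In the graphical construction discrepancies spread at bounded speed. So, for large $C_1$, the deletion does not affect $X$ up to time $\tau$, with probability tending to one. With the same high probability, all particles stay in $[-2C_1\tau,2C_1\tau]$.

Apply Lemma 3.1 to this finite reversed system, with $\mathbb Q=\mathbb P^*$, $\Lambda=[-3C_1\tau,3C_1\tau]$ and $\theta_e=\frac12$. There are $o(\tau)$ particles, so $S_\Lambda=|\Lambda|s(0)+o(\tau)$ at all times.

The two ends of $\Lambda$ are empty with probability $1-o(1)$. Hence the telescoping sum from (2.1) has mean $o(1)$. For a boundary bond, Cauchy–Schwarz gives $\Psi_e^{1/2}\le C\,\mathbb P^*(c_e^*\ne0)^{1/2}=o(1)$. Therefore
$$\int_0^\tau\sum_e\mathcal D_e\,dt=o(\tau).$$

Let $F_y$ be the indicator that the second particle in $\Lambda$ is at $y$ and the first is within distance $3R$ of it. Put $B=[y-K,y)$. The Gibbs weights of the positions of a single particle in $B$ are comparable, so
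$$\Pi_BF_y\le\frac CK\,\mathbf 1\{\text{the second particle is at }y\}.$$
Sum Lemma 3.2(a) over $|y|\le2C_1\tau$ and average over time. Then let $\tau\to\infty$ and $K\to\infty$. The mean fraction of time during which the first two particles are within distance $3R$ tends to zero.

At all other times, $X$ has the drift of an isolated reversed particle. Under $\mu_\rho$, two given sites are both occupied with probability $O(\rho^2)$. So this drift is $\lim_{\rho\to0}(-j(\rho)/\rho)=-v_0$. The drift is always bounded, and the martingale part of $X_\tau$ has variance $O(\tau)$. The lemma follows. ∎

Now take any sequence $t\to\infty$ and initial configurations in $\mathcal Y_t$. Along a subsequence, their rescaled heights converge to some $g\le\phi$. The spatial reflection of the reversed process has flux $j$. By Corollary 2.8, the rescaled reversed height at time $rt$, for $0<r<1$, converges to
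$$\max_v\Bigl\{g(v)-r\phi\Bigl(\frac{v-u}r\Bigr)\Bigr\}\le(1-r)\,\phi\Bigl(\frac u{1-r}\Bigr).$$
The inequality follows from $g\le\phi$ and the convexity of $\phi$. Since $\phi(v_0)=0$, only $o(t)$ particles lie to the left of $v_0(1-r)t$ at time $rt$, in probability.

Fix an integer $m$ and put $\tau=t/m$. Define the lags $Z_i=v_0(t-i\tau)-X_{i\tau}$ for $0\le i\le m$. Then $Z_0\le0$. With probability tending to one, the following hold for every $i<m$:

- $Z_{i+1}\le Z_i+C_2\tau$, because $X$ has bounded speed;
- $Z_{i+1}\le Z_i+o(t)$ if $Z_i\ge C_1\tau$, by Lemma 5.2 and the Markov property.

It follows that $-X_t=Z_m\le(C_1+C_2)t/m+o(t)$. Since $m$ is arbitrary, $X_t\ge-o(t)$ in probability.

Exchanging particles with holes and reflecting space gives the corresponding bound for the rightmost hole. So $|\eta_t^*|/t\to0$ in probability. The Poisson bound of Section 2.2 gives uniform integrability, and hence convergence in mean. ∎

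## Appendix A. Equilibrium measures

We use the following standard facts on finite range interactions in one dimension [Lan73, Geo93, Geo11].

For each $\lambda\in\mathbb R$, the Hamiltonian $H-\lambda\sum_x\eta(x)$ has a unique Gibbs measure. It is an exponentially mixing $R$-step Markov chain. Its pressure $P(\lambda)$ is analytic with $P''>0$, and its density $\rho=P'(\lambda)$ ranges over $(0,1)$. The free energy
$$s(\rho)=\sup_\lambda\{\lambda\rho-P(\lambda)\}$$
is continuous and strictly convex on $[0,1]$, with $s'=\lambda$ and $s''=1/A$.

Given all other sites, the odds that a site is occupied are $e^{\lambda+O(1)}$. Hence $s'(\rho)=\log\frac\rho{1-\rho}+O(1)$. Also, local conditional laws extend continuously to the point masses at $\rho=0$ and $\rho=1$. For local $g$, the function $\hat g$ is continuous on $[0,1]$ and analytic on $(0,1)$.

Let $B=(x,x+k]$ and $B'=(x',x'+k]$ be disjoint. The equivalence of ensembles gives, as $k\to\infty$, uniformly in particle numbers and boundary conditions,
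$$\log\sum_{\xi\in\{0,1\}^B:\ \sum\xi=n}e^{-H_B(\xi)}=-ks(n/k)+o(k), \tag{A.1}$$
$$\Pi_B\Bigl|\frac1k\sum_{y\in B}g_y-\hat g(\rho_k(x))\Bigr|\to0. \tag{A.2}$$
The interaction between $B$ and $B'$ is bounded. So (A.1) and the strict convexity of $s$ imply, uniformly also in the positions of the blocks,
$$\Pi_{B\cup B'}\,|\rho_k(x)-\rho_k(x')|\to0. \tag{A.3}$$

The boundary interaction of a block is bounded independently of $\lambda$. Therefore, for $W$ disjoint from $B$, uniformly in $\lambda$ and $k$,
$$-\log\mu_\rho(\eta_B\mid\eta_W)=H_B-\lambda k\rho_k(x)+kP(\lambda)+O(1). \tag{A.4}$$
Finally, the transfer matrix representation on a long interval $\Lambda$ reads
$$\log\mu_\rho(\eta_\Lambda)=-H_\Lambda+\lambda\sum_{i\in\Lambda}\eta(i)+F_-+F_+, \tag{A.5}$$
where $F_-$ and $F_+$ depend on the first and last $R$ sites of $\Lambda$.

*Proof of Lemma 2.3.* Let $\alpha=\sum(c_e^*-c_e)$, summed over the bonds with base $0$. By Assumption 2.1(1), $\sum_x\alpha_x$ vanishes over a period of any periodic configuration. View $\alpha$ as a function on the edges of the de Bruijn graph of words of length $4R$. This graph is strongly connected, and $\alpha$ sums to zero on every cycle. Hence $\alpha=G-G_1$ for a local $G$.

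The change of variables $\eta\mapsto\eta^e$ gives $\mu_\rho((c_e^*-c_e)F)=\mu_\rho(c_e\nabla_eF)$. It also shows that the reversed flux is $-j$. For local $F$ and large $n$ we get
$$\mu_\rho(\mathcal LF)=\mu_\rho\bigl(F\,(G_{-n}-G_{n+1})\bigr),$$
which tends to $0$ by mixing. So $\mu_\rho$ is stationary.

Taking $F=\eta(y)$, multiplying by $y$ and summing, we obtain
$$j(\rho)=\sum_yy\operatorname{Cov}(\alpha,\eta(y))=-\sum_y\operatorname{Cov}(G,\eta(y))=-A(\rho)\hat G'(\rho).$$
This proves (2.1) and $q'=s'j'$. Since $|j(\rho)|\le C\rho(1-\rho)$, the product $s'j$ tends to zero at both endpoints. ∎
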